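\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\G{\mathbb{G}}
\def\eps{\varepsilon}

\title{Time-optimal controls with uncountably many switchings,\\ and prescribed time scales of accumulation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a polynomial single-input control system in $\R^{11}$ with the following property. For every non-empty closed nowhere dense set $K\subset[0,1]$, there are two points joined by exactly one trajectory, whose control is bang-bang outside $K$ and whose switchings accumulate exactly on $K$. Hence time-optimal trajectories of analytic systems may be forced to have uncountably many switchings, and even a switching set of positive measure. This answers two questions of Agrachev, and shows that the regularity theorem of Sussmann (1986) is sharp. The proof makes a polynomial system behave like a sampled-data system whose controlling times form an arbitrary time scale.
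\end{abstract}

\section{Introduction}

The existence theorems of optimal control theory produce controls that are merely measurable, and a classical problem is to decide how much more regular they can be chosen. The basic setting is the time-optimal problem for the single-input system
\begin{equation}\label{sys}
\dot q(t)=f_0(q(t))+u(t)f_1(q(t)),\qquad |u(t)|\leq 1,
\end{equation}
where $f_0$ and $f_1$ are vector fields on a manifold and $u$ is measurable. A time $t$ is a \emph{switching time} of a trajectory if the trajectory is not $C^\infty$ on any neighborhood of $t$. These times form a closed set, the \emph{switching set}. The trajectory is \emph{bang-bang} if $|u|=1$ almost everywhere.

\medskip

For \emph{smooth} vector fields there is no general regularity: any measurable control is the only one joining two suitable points of a suitable smooth system \cite{sussmann86}. For \emph{generic} smooth vector fields, switchings may accumulate along extremals in a stable way \cite{kupka,zelikin}. However, Boarotto and Sigalotti \cite{boarotto} proved that time-optimal trajectories of generic systems have countably many switchings, and that accumulations can be iterated only a bounded number of times.

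\medskip

For \emph{real analytic} vector fields, with no genericity assumption, one has to ask for the best trajectory between two given points. In dimension two, a time-optimal trajectory can be chosen with finitely many switchings \cite{sussmann87}. This fails from dimension three on, because of the example of Fuller \cite{fuller}, where switchings accumulate at one time. The general positive result is a theorem of Sussmann \cite{sussmann86}: if some control steers $q_0$ to $q_1$, then so does a control that is analytic on an open dense subset of its interval of definition. Sussmann left open how much more can be said. Agrachev \cite[Problem I.B]{agrachev} reviews the known refinements and raises two questions, the first of which he singles out as the main one. Assume that $f_0$ and $f_1$ are analytic, and that two points are joined by a time-optimal trajectory.
\begin{itemize}
\item[(Q1)] Are they joined by a time-optimal trajectory with at most countably many switching times?
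\item[(Q2)] Are they joined by a time-optimal trajectory whose switching set has measure zero?
\end{itemize}
As far as we know, both questions have remained open. In the related setting of analytic sub-Riemannian structures, non-smooth length minimizers have been found only recently \cite{chitour,rossi}.

\paragraph{A polynomial counterexample.}
Both questions have a negative answer.

\begin{theorem}\label{thmintro}
There exist polynomial vector fields $f_0$ and $f_1$ on $\R^{11}$ for which \eqref{sys} has the following properties.
\begin{itemize}
\item There are two points joined by exactly one trajectory, and this trajectory is bang-bang with uncountably many switching times.
\item For every $\kappa\in(0,1)$, there are two points joined by exactly one trajectory. It is defined on $[0,1]$, and its switching set has Lebesgue measure at least $\kappa$.
\end{itemize}
\end{theorem}

Each of these trajectories is, in particular, the only time-optimal one between its endpoints.

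\paragraph{Extension to arbitrary nowhere dense time scales.}
Our main result (Theorem~\ref{thmmain}) is more precise. With one and the same system, the set of accumulation points of the switchings can be any non-empty closed nowhere dense subset of $[0,1]$. By Sussmann's theorem, no other set can occur for a unique trajectory of an analytic system. We also obtain the same behavior on free nilpotent Lie groups, and for a controllable analytic system on a compact manifold (Theorem~\ref{thmgroups}).

Our construction resembles the sampled-data systems on time scales of Bourdin and Tr\'elat \cite{bourdin}. There, the state evolves on one time scale, whereas the control is chosen on a smaller closed set of times, possibly a Cantor set, and is held on the gaps of that set. In \cite{bourdin} this set is given. Here we make it an unknown of an ordinary control problem. An algebraic constraint forces three state variables to vanish on a time scale and to describe a zigzag of prescribed shape on each gap. The shape is a sampled-data control, which drives three further variables through a finite list of linear operations.

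Finite sequences of such operations provide needle-like variations, supported in very short intervals. They increase the criterion only if they are placed at times encoded in the binary digits of one initial coordinate. The optimal trajectory has to use all of them, and they accumulate on the prescribed set.

Three other ingredients have predecessors. Confining trajectories to a closed set by an integral constraint is the classical way to build smooth counterexamples such as those of \cite{sussmann86}. Gluing solutions of an algebraic differential equation along its singular locus is the mechanism of Rubel's universal equation \cite{rubel}. Storing infinitely many bits in a real number, and reading them with a shift, is standard in analog computation (see \cite{moore}, and \cite{bournez} for polynomial differential equations).

\paragraph{Organization of the paper.}
Section~\ref{secmain} defines the system and states Theorem~\ref{thmmain}. Section~\ref{secappli} contains consequences and comments. All proofs are in Section~\ref{secproofs}.

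\section{Main result}\label{secmain}

\subsection{Preliminaries on time scales}

In this paper, a \emph{time scale} is a closed set $\T\subset[0,1]$ containing $0$ and $1$. Its \emph{gaps} are the connected components of $[0,1]\setminus\T$. As in \cite{bourdin}, a sampled-data control takes one value on each gap. In our case this value consists of a size $h>0$ and a finite word of \emph{modes} $i\in\{1,\ldots,8\}$. We set
$$\rho_i=\sqrt{i/(i+1)}.$$

\begin{definition}\label{defzigzag}
Let $h>0$ and let $(i_1,\ldots,i_p)$, $p\geq0$, be a word of modes. A \emph{zigzag} of size $h$ with this word is a Lipschitz function on an interval that moves monotonically from each of the values
$$0,\quad h,\quad -\rho_{i_1}h,\quad \rho_{i_1}h,\quad\ldots,\quad -\rho_{i_p}h,\quad \rho_{i_p}h,\quad -h,\quad 0$$
to the next one. It moves at unit speed, except that it may \emph{pause} at level $0$ when it changes sign. The open time interval of an ascent from $-\rho_ih$ to $\rho_ih$ is an \emph{active arc}, of mode $i$ and size $h$. The zigzag is \emph{idle} if $p=0$. It is \emph{simple} if $p=1$ and it has no pause.
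\end{definition}

A simple zigzag lasts $4(1+\rho_i)h\leq 8h$, and an idle zigzag without pause lasts $4h$.

We write $\{a\}$ for the fractional part of a real number $a$. We fix once and for all $\alpha\in(0,1)$ whose binary expansion contains every finite word. Then $\alpha$ is irrational, and the sequence $\alpha_k=\{2^k\alpha\}$ visits every open subinterval of $(0,1)$ infinitely often.

\subsection{The control system}\label{secsystem}

The state is
$$q=(x,\theta,Y,R,G_1,G_2,E)\in\R^{11},\qquad Y=(y,w_1,w_2),\qquad R=(r,s,z).$$
Here $x$ is a clock, $\theta$ is a constant, $Y$ produces the zigzags, $R$ is a register, $G_1$ and $G_2$ are two criteria, and $E$ enforces the constraint. Let
$$F_0=w_2-w_1^2-2y^2w_1,\qquad F_i=w_2-(2i+1)w_1^2\quad(1\leq i\leq 8).$$
For each mode $i$, set
$$\gamma_i=\frac{15\cdot4^{i}\,(i+1)^{15}}{4\rho_i^5},\qquad
\varphi_i=\frac{\gamma_i\,y^2}{2^8\prod_{1\leq j\leq 8,\,j\neq i}(i-j)}\prod_{0\leq j\leq 8,\,j\neq i}F_j .$$
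The polynomial $\varphi_i$ vanishes wherever some $F_j$ with $j\neq i$ vanishes. On $\{F_i=0\}$ we have $F_j=2(i-j)w_1^2$ for $j\geq1$, and
\begin{equation}\label{eqsheet}
F_0=2w_1(iw_1-y^2),\qquad \varphi_i=\gamma_i\,w_1^{15}\,y^2\,(iw_1-y^2).
\end{equation}
We also introduce the polynomials
$$I_i=\gamma_i\,w_1^{15}\Big(\frac{iw_1y^3}{3}-\frac{y^5}{5}\Big),\qquad \nu_i=16^i\big((i+1)w_1\big)^{35}.$$

Each mode has a direction $D_i\in\R^3$ and a \emph{test}. The test is a system of equations in a time $m$, an amount $v$ and a point $\bar R=(\bar r,\bar s,\bar z)$. We write $e=2r-z$ and $\bar e=2\bar r-\bar z$.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|}
\hline
mode & name & direction $D_i$ & test\\ \hline
$1$ & load & $(1,1+\alpha,1+\theta)$ & $\bar R=\bar rD_1$, \ $4\bar r^2=v^2$\\ \hline
$2,3,4,5$ & shift & $-(1,d,d')$, \ $d,d'\in\{1,2\}$ & $4\bar r^2=9v^2$\\ \hline
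$6$ & read & $(0,-1,0)$ & $2\bar s=(1+m)\bar r$, \ $4\bar s^2=v^2$\\ \hline
$7$ & align & $-(2,0,3)$ & $\bar s=0$, \ $4\bar e^2=v^2$\\ \hline
$8$ & unload & $-(1,0,2)$ & $\bar s=0$, \ $\bar e=0$, \ $4\bar r^2=v^2$\\ \hline
\end{tabular}
\end{center}
The four shift modes correspond to the four pairs $(d,d')$. Let $T_i(m,v^2,\bar R,\theta)$ be the sum of the squared differences between the two sides of the equations in the test of mode $i$. We define the nonnegative polynomial
$$P=\Big(\prod_{j=0}^8F_j\Big)^2+\sum_{i=1}^8\varphi_i^2\;T_i\big(x-y,\ \nu_i,\ R-I_iD_i,\ \theta\big).$$
Our system is
\begin{equation}\label{eqS}
\left\{\begin{aligned}
&\dot x=1,\qquad \dot\theta=0,\\
&\dot y=u,\qquad \dot w_1=y(1-u),\qquad \dot w_2=2y^3(1-u),\\
&\dot R=\sum_{i=1}^8\varphi_i\,D_i,\\
&\dot G_1=2r\varphi_8-r^2,\qquad \dot G_2=y^2,\qquad \dot E=P,
\end{aligned}\right.\qquad |u|\leq1 .
\end{equation}
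It has the form \eqref{sys} with polynomial vector fields. It is triangular: the derivative of each coordinate depends only on $u$ and on the preceding coordinates. In particular its solutions are global.

\subsection{Prescribing the accumulation set of the switchings}

\begin{theorem}\label{thmmain}
Let $K\subset[0,1]$ be non-empty, closed and nowhere dense. There exist $q_0,q_1\in\R^{11}$ that are joined by exactly one trajectory of \eqref{eqS}. This trajectory is defined on $[0,1]$, and its control $u_K$ has the following properties:
\begin{itemize}
\item on every compact interval contained in $[0,1]\setminus K$, it takes the values $\pm1$ and has finitely many jumps;
\item every point of $K$ is an accumulation point of its jumps;
\item it vanishes almost everywhere on $K$.
\end{itemize}
Thus the switching set is the union of $K$ and of countably many isolated points, and its set of accumulation points is exactly $K$.
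\end{theorem}

Theorem~\ref{thmintro} follows by taking for $K$ first the middle-thirds Cantor set, and then a Cantor set of measure at least $\kappa$.

\begin{remark}
The assumption on $K$ is necessary. If two points are joined by exactly one trajectory of an analytic system \eqref{sys}, then the theorem of Sussmann recalled in the introduction shows that its switching set is nowhere dense, and so is the set of its accumulation points.
\end{remark}

\begin{remark}
It is recalled in \cite[Problem I.B]{agrachev} that, for analytic systems, a time-optimal trajectory can be chosen so that its switching set is not a Cantor set. This agrees with Theorem~\ref{thmmain}, since our switching sets always have isolated points.
\end{remark}

\begin{remark}
The constant covector $-dE$ lifts our trajectories to singular extremals, because $P$ and its differential vanish along them. The maximum principle therefore gives no information here, and optimality will be proved by a direct comparison.
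\end{remark}

\section{Applications and further comments}\label{secappli}

\subsection{Nilpotent groups and controllable systems}

System \eqref{eqS} is not controllable, and it has a clock and a first integral among its coordinates. None of these features is essential. Let $\G_N$ be the simply connected free nilpotent Lie group of step $N$ on two generators $X_0$ and $X_1$, viewed as left-invariant vector fields. Let $\mathbf{1}$ be its identity.

\begin{theorem}\label{thmgroups}
There exists $N_0$ such that, for every $N\geq N_0$, there is a cocompact lattice $\Lambda\subset\G_N$ with the following properties. Let $K$ and $u_K$ be as in Theorem~\ref{thmmain}, and let $p_K$ be the point reached from $\mathbf{1}$ with the control $u_K$ by the system
\begin{equation}\label{eqgroup}
\dot p=X_0(p)+uX_1(p),\qquad |u|\leq1 .
\end{equation}
\begin{enumerate}
\item The control $u_K$ is the only one that steers $\mathbf{1}$ to $p_K$.
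\item The analytic system induced by \eqref{eqgroup} on the compact manifold $\Lambda\backslash\G_N$ is controllable, and $u_K$ is the only time-optimal control from $\Lambda$ to $\Lambda p_K$.
\item For the driftless system $\dot p=u_0X_0+u_1X_1$ with $|u_0|,|u_1|\leq1$, the only time-optimal control from $\mathbf{1}$ to $p_K$ is $(1,u_K)$.
\end{enumerate}
\end{theorem}

By the last item, the Carnot group $\G_N$ with its $\ell^\infty$ sub-Finsler metric has pairs of points whose unique shortest path is non-smooth on a set of times of positive measure.

\subsection{Failure of several regularity properties}

\paragraph*{Iterated accumulations.}
Countable compact subsets of $[0,1]$ are nowhere dense, and their Cantor--Bendixson ranks are unbounded among countable ordinals. Hence the generic bound of \cite{boarotto} has no counterpart for polynomial systems, even for one fixed system and bang-bang trajectories.

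\paragraph*{Hausdorff dimension.}
For every $d\in[0,1]$ there is a Cantor set of measure zero and Hausdorff dimension $d$. Hence the switching set of a unique bang-bang time-optimal trajectory can have any dimension in $[0,1]$.

\paragraph*{Riemann integrability.}
Every neighborhood of a point of $K$ contains an interval where $u_K=1$ and an interval where $u_K=-1$. So no representative of $u_K$ is continuous at any point of $K$. If $K$ has positive measure, then $q_1$ is reachable from $q_0$, but not with a Riemann integrable control.

\paragraph*{Questions that we do not settle.}
We have not tried to minimize the dimension, and we do not know whether (Q1) fails in dimension three. When $K$ has positive measure, $u_K$ is not bang-bang, and we do not know whether it could be made so. Our argument does not apply to sub-Riemannian length minimizers.

\section{Proofs}\label{secproofs}

Section~\ref{secprelim} describes the trajectories that satisfy the constraint $P=0$. Section~\ref{secneedle} introduces the needle-like variations, and shows that nothing else can increase $G_1$. Theorems~\ref{thmmain} and~\ref{thmgroups} are proved in Sections~\ref{secproofmain} and~\ref{secproofgroups}.

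\subsection{Preliminaries}\label{secprelim}

We say that a trajectory of \eqref{eqS} on $[0,1]$ is \emph{constrained} if it starts from a point $(0,\theta,0,\ldots,0)$ and satisfies $Y(1)=0$ and $E(1)=0$. Then $x(t)=t$. Since $P\geq0$, the function $P$ vanishes identically along such a trajectory.

\subsubsection{The time scale of a constrained trajectory}

\begin{lemma}\label{lemzigzag}
Consider a constrained trajectory, and let $\T=\{t\mid Y(t)=0\}$. On each gap of $\T$, the function $y$ is a zigzag. Moreover,
\begin{equation}\label{eqarcs}
\begin{cases}
F_i=0\text{ and }w_1=h^2/(i+1)&\text{on each active arc of mode $i$ and size $h$},\\
F_0=0&\text{outside the active arcs}.
\end{cases}
\end{equation}
Conversely, let $y$ be a zigzag on each gap of a time scale $\T$, and let $y=0$ on $\T$. Then $u=\dot y$ is an admissible control, and the solution $Y$ issued from $0$ vanishes on $\T$ and satisfies \eqref{eqarcs}.
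\end{lemma}

\begin{proof}
At every time, at least one of $F_0,\ldots,F_8$ vanishes. Along any trajectory,
\begin{gather*}
\dot F_0=-2yw_1(1+u),\qquad \dot F_i=2y(1-u)\big(y^2-(2i+1)w_1\big),\\
\frac{d}{dt}(w_1+y^2)=y(1+u).
\end{gather*}
The derivative of a Lipschitz function vanishes almost everywhere on each of its level sets. Therefore, almost everywhere:
\begin{itemize}
\item[(a)] $u=0$ where $y=0$;
\item[(b)] $u=1$ where $w_1=0$ and $y\neq0$;
\item[(c)] $u=-1$ where $F_0=0$ and $yw_1\neq0$;
\item[(d)] $u=1$ where $F_i=0$, $y\neq0$ and $y^2\neq(2i+1)w_1$, for $i\geq1$.
\end{itemize}
Let $(t_0,t_1)$ be a connected component of $\{w_1\neq0\}$, so that $w_1(t_0)=w_1(t_1)=0$. Let $O$ be the open subset of $(t_0,t_1)$ where $F_0\neq0$.

\emph{Step 1: the components of $O$.} Let $(a,b)$ be a component of $O$. When $w_1\neq0$, at most one of $F_1,\ldots,F_8$ vanishes. By connectedness, the same $F_i$ vanishes on all of $(a,b)$. By \eqref{eqsheet}, the function $y^2-iw_1$ has a constant nonzero sign on $(a,b)$, and at each of the times $a$ and $b$ we have $w_1=0$ or $y^2=iw_1$.

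If $w_1<0$ on $(a,b)$, then $w_1$ is constant by (d), and neither alternative can hold at $a$. Hence $w_1>0$.

Assume that $y^2>iw_1$ on $(a,b)$. Then $y$ has a constant sign there.
\begin{itemize}
\item If $y>0$, then $w_1$ is nondecreasing, so that $w_1(b)>0$ and $y^2=iw_1$ at $b$. By (d), just before $b$ the function $w_1$ is constant and $y^2$ is increasing. This gives $y^2<iw_1$ there, a contradiction.
\item If $y<0$, then $w_1$ is nonincreasing, so that $w_1(a)>0$ and $y^2=iw_1$ at $a$. By (d), just after $a$ the function $w_1$ is constant and $y^2$ is decreasing, which is again a contradiction.
\end{itemize}
Thus $y^2<iw_1$ on $(a,b)$. By (a) and (d), $w_1$ is a positive constant on $[a,b]$, and $y$ rises from $-\sqrt{iw_1}$ to $\sqrt{iw_1}$, at unit speed except for a possible pause at $0$.

\emph{Step 2: the interval $(t_0,t_1)$.} By (c), the derivative of $w_1+y^2$ vanishes almost everywhere on $(t_0,t_1)\setminus O$. By Step 1, its increment over each component of $O$ is zero. Hence $w_1+y^2$ equals a constant $H$ on $[t_0,t_1]\setminus O$. In particular $y(t_0)^2=y(t_1)^2=H$, and $(i+1)w_1=H$ on every component of $O$ with index $i$.

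If $H=0$, then $O$ is empty, and $y$ is nonincreasing by (a) and (c). This gives $y=0$ and $w_1=0$ on $[t_0,t_1]$, which is absurd. So $H=h^2$ with $h>0$.

On a component of $O$, the function $y$ rises from $-\rho_ih$ to $\rho_ih$. There are therefore finitely many such components. Outside them $y$ descends, at unit speed except for pauses at $0$. Since $\rho_i<1$, it follows that $y(t_0)=h$ and $y(t_1)=-h$.

\emph{Step 3: the times where $w_1=0$.} At these times $w_2=0$, since all the $F_j$ are equal to $w_2$. Let $(a,b)$ be a component of $\{y>0\}$ that contains such a time. A component of $\{w_1\neq0\}$ ends at a time where $y<0$, so if it meets $(a,b)$ it extends beyond $b$. Moreover some component does meet $(a,b)$: otherwise $y$ would increase on $(a,b)$ by (b), whereas $y(b)=0$. Hence $w_1=0$ on an initial part $[a,t_0]$, on which $y$ rises from $0$ at unit speed, and $t_0$ is the left end of a component of $\{w_1\neq0\}$.

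In the same way, every time where $w_1=0$ and $y<0$ lies in an ascent to $0$ at unit speed, with $w_1=0$, that starts at the right end of a component of $\{w_1\neq 0\}$. Together with Step 2, this proves the first assertion.

\emph{Step 4: the converse.} On a zigzag, $w_1$ and $w_2$ are constant during ascents and pauses. During descents, $w_1=h^2-y^2$ and $w_2=h^4-y^4$. This gives \eqref{eqarcs} on the zigzag, and shows that the increment of $Y$ over the zigzag is zero. Since $\dot Y=0$ almost everywhere on $\T$, we conclude by summing over the gaps.
\end{proof}

\subsubsection{Motion of the register}

By \eqref{eqarcs}, all the $\varphi_i$ vanish outside the active arcs, and only $\varphi_i$ can be nonzero on an active arc of mode $i$. On such an arc, of size $h$, we define $m$ as the first time at which $y=0$. We set $\bar R=R(m)$, and we call
\begin{equation}\label{eqamount}
v=4^ih^{35}
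\end{equation}
the \emph{amount} of the arc.

\begin{lemma}\label{lemregister}
Let $Y$ be as in Lemma~\ref{lemzigzag}. Then $\dot R=0$ outside the active arcs. On an active arc of mode $i$, the point $R$ moves monotonically along the segment from $\bar R-\frac v2D_i$ to $\bar R+\frac v2D_i$, and lies in the interior of this segment.

If the trajectory is constrained, then every active arc passes the test of its mode. Conversely, if the active arcs have no pause and pass their tests, and if $x(t)=t$, then $P$ vanishes identically.
\end{lemma}

\begin{proof}
On the arc, $w_1$ is constant and $iw_1=\rho_i^2h^2$. By \eqref{eqsheet}, $\varphi_i>0$ where $y\neq0$, and $\varphi_i=0$ where $y=0$. Since $u=1$ where $y\neq0$, we have $\dot I_i=\varphi_i$, and therefore $R=\bar R+I_iD_i$. The function $I_i$ is odd in $y$, and its total increment is
$$\gamma_i\Big(\frac{h^2}{i+1}\Big)^{15}\frac{4}{15}(\rho_ih)^5=4^ih^{35}=v .$$
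Moreover $\nu_i=v^2$ on the arc. We have $x-y=m$ on its first half, and on the whole arc if there is no pause. At those times, $P=\varphi_i^2\,T_i(m,v^2,\bar R,\theta)$. Outside the active arcs, $P=0$ by \eqref{eqarcs}. The lemma follows.
\end{proof}

\subsection{Needle-like variations}\label{secneedle}

Throughout this section, $\theta\in(0,1)$ is irrational and $\theta_k=\{2^k\theta\}$. An integer $k\geq0$ is said to be \emph{marked} if $\theta_k>1/2$. In that case we set
$$\delta_k=2^{-k}(2\theta_k-1)\in(0,2^{-k}).$$

\subsubsection{Blocks}

Let $k$ be marked, let $\eta>0$ and let $\eps=\eta^{35}$. The \emph{block} $\mathcal B(k,\eta)$ is a concatenation of $k+4$ simple zigzags. Their modes and amounts are listed below, together with the value of $R$ after each of them when $R=0$ initially. Their sizes are then determined by \eqref{eqamount}.
\begin{center}
\renewcommand{\arraystretch}{1.25}
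\begin{tabular}{|c|c|c|}
\hline
mode & amount & new value of $R$\\ \hline
load & $\eps$ & $\eps\,(1,1+\alpha,1+\theta)$\\ \hline
$j$-th shift, $1\leq j\leq k$ & $\eps2^{-j}$ & $\eps2^{-j}(1,1+\alpha_j,1+\theta_j)$\\ \hline
read & $\eps2^{-k}(1+\alpha_k)$ & $\eps2^{-k}(1,0,1+\theta_k)$\\ \hline
align & $\eps2^{-k}(1-\theta_k)$ & $\eps\delta_k(1,0,2)$\\ \hline
unload & $\eps\delta_k$ & $0$\\ \hline
\end{tabular}
\end{center}
In the $j$-th shift, $d-1$ and $d'-1$ are the $j$-th binary digits of $\alpha$ and $\theta$. The block is placed on the time axis so that $m=\alpha_k$ for its read arc.

The value $\bar R$ of each arc is the midpoint of two consecutive values of $R$, and one checks from the two tables that all the tests are passed. The function $r$ is positive exactly between the beginning of the first active arc and the end of the last one. We call this open interval the \emph{core} of the block.

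\begin{lemma}\label{lemblock}
There exist $L,c_*>0$, independent of $\theta$, $k$ and $\eta$, with the following properties. The block $\mathcal B(k,\eta)$ lasts at most $L\eta$. The integral of $r^2$ over it equals $c_k\eta^{71}$, where $c_k\geq c_*$ does not depend on $\eta$. The increment of $G_1$ over it equals
\begin{equation}\label{eqgain}
\delta_k^2\eta^{70}-c_k\eta^{71}.
\end{equation}
This function of $\eta>0$ attains its maximum $g_k>0$ at a single point $\eta_k$, and $\eta_k\leq4^{-k}/c_*$.
\end{lemma}

\begin{proof}
By \eqref{eqamount}, the sizes are at most $2^{-j/35}\eta$, $0\leq j\leq k$, for the first $k+1$ zigzags, and at most $\eta$ for the last three. So we can take $L=8(3+\sum_{j\geq0}2^{-j/35})$.

Multiplying $\eta$ by $\lambda$ multiplies all durations by $\lambda$, and $r$ by $\lambda^{35}$. Hence $\int r^2=c_k\eta^{71}$. The load arc alone contributes $c_*\eta^{71}$, where $c_*>0$ does not depend on $k$ or $\theta$.

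On the unload arc, $2r\varphi_8=-2r\dot r$, and its integral is $(\eps\delta_k)^2$. This gives \eqref{eqgain}. Finally, $\eta_k=70\delta_k^2/(71c_k)$.
\end{proof}

\subsubsection{Rigidity of the blocks}

Consider a constrained trajectory. By its test, an unload arc either takes $R$ from $v(1,0,2)$ to $0$, or takes it from $0$ to $-v(1,0,2)$. The integral of $2r\varphi_8$ over the arc is $v^2$ in the first case, and $-v^2$ in the second. In the first case we say that the arc is \emph{paying}.

\begin{lemma}\label{lemrigid}
Let $C$ be the connected component of $\{r>0\}$ that contains a given paying arc. Then $C$ contains no other paying arc. There exist a marked integer $k$ and $\eta>0$ such that $\alpha_k\in C$, the amount of the paying arc is $\delta_k\eta^{35}$, and
$$\int_Cr^2\,dt\geq c_k\eta^{71}.$$
If equality holds, then $C$ is the core of $\mathcal B(k,\eta)$, and on $C$ the function $y$ and the active arcs are those of this block.
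\end{lemma}

\begin{proof}
Write $C=(t_0,t_1)$. As $r(0)=0$, we have $r(t_0)=0$. A paying arc ends with $r=0$, so the given one is of the form $(a,t_1)$, and there is no other in $C$.

\emph{Step 1: the load.} The function $r$ increases only on load arcs, so some load arc meets $C$. By its test, a load arc takes $R$ either from $0$ to $vD_1$ or from $-vD_1$ to $0$. Only the first kind can meet $C$, and it then starts at $t_0$. So $C$ contains exactly one load arc $(t_0,b)$, and $R(b)=\eps D_1$ for some $\eps>0$.

All the other active arcs that meet $C$, except the paying one, lie in $[b,a]$ and have modes $2,\ldots,7$. Hence $r$ and $s$ are nonincreasing on $[b,a]$. Since $s(a)=0$, we have $r\geq r(a)>0$ and $s\geq0$ on $[b,a]$.

\emph{Step 2: the order of the arcs in $[b,a]$.} On a shift arc we have $\bar r=3v/2$, so $r$ goes from $2v$ to $v$. Thus there are finitely many shift arcs, say $k\geq0$.

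On a read arc we have $\bar s>0$, so $\bar s=v/2$ and the arc ends with $s=0$. Shift arcs and read arcs both decrease $s$ by a positive amount. Hence there is at most one read arc, and it follows all the shift arcs. Align arcs require $s=0$, so they follow all the shift and read arcs.

\emph{Step 3: the shifts and the read.} After the $j$-th shift, $R=\eps2^{-j}(1,\xi_j,\zeta_j)$, where
$$\xi_0=1+\alpha,\qquad\zeta_0=1+\theta,\qquad \xi_j=2\xi_{j-1}-d_j,\qquad \zeta_j=2\zeta_{j-1}-d'_j,$$
with $d_j,d'_j\in\{1,2\}$. In particular $\xi_j-2^j\alpha$ and $\zeta_j-2^j\theta$ are integers, so that $\xi_j$ and $\zeta_j$ are irrational.

Since $\xi_k\neq0$ and $s(a)=0$, the read arc exists. Its test gives $\xi_k=1+m\in(1,2)$. Hence $\xi_k=1+\alpha_k$, and $m=\alpha_k\in C$.

\emph{Step 4: the alignment.} Between the read arc and $a$, there are only align arcs. Each of them decreases $e=2r-z$ by its amount, and $e(a)=0$. Hence $e\geq0$ on this interval. After the read arc, $e=\eps2^{-k}(2-\zeta_k)\neq0$. So $\zeta_k<2$, and there is at least one align arc.

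On an align arc we have $\bar e>0$, so $\bar e=v/2$ and the arc ends with $e=0$. Therefore there is exactly one, and its amount is $\eps2^{-k}(2-\zeta_k)$. It follows that
$$0<r(a)=\eps2^{-k}(2\zeta_k-3).$$
Thus $\zeta_k\in(3/2,2)$. This means that $\zeta_k=1+\theta_k$, that $k$ is marked, and that $r(a)=\eps\delta_k$.

Since $\xi_{j-1}=(\xi_j+d_j)/2$, a backward induction shows that all the $\xi_j$ lie in $(1,2)$. The same holds for the $\zeta_j$. So $\xi_j=1+\alpha_j$ and $\zeta_j=1+\theta_j$ for all $j\leq k$. We conclude that the active arcs in $C$ have the same modes and amounts, hence the same sizes, as those of $\mathcal B(k,\eta)$ with $\eta=\eps^{1/35}$.

\emph{Step 5: the durations.} We claim that two consecutive active arcs in $C$ lie in different zigzags. Otherwise they would have the same size. By \eqref{eqamount}, their modes $i,i'$ and their amounts $v,v'$ would then satisfy $v'/v=4^{i'-i}$. But:
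\begin{itemize}
\item if the second arc is a shift, then $v'/v=1/2$;
\item if it is the read, then $v'/v=1+\alpha_k$ is irrational;
\item if it is the align, then $v'/v<1$, whereas $4^{i'-i}=4$;
\item if it is the unload, then $v'/v=(2\theta_k-1)/(1-\theta_k)$ is irrational.
\end{itemize}
This proves the claim.

Consequently, $y$ is obtained on $C$ from the core of $\mathcal B(k,\eta)$ by inserting extra time: pauses, times of $\T$, and idle zigzags. During this extra time, $r$ is positive and does not move. This proves the inequality. If equality holds, no time is inserted, and the position of $C$ is fixed by $m=\alpha_k$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmmain}}\label{secproofmain}

\subsubsection{Choice of $\theta$}

Let $(a_j)_{j\geq1}$ be a sequence of points of $K$ in which every point of some countable dense subset of $K$ occurs infinitely often. We choose by induction closed intervals of positive length
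$$J_j\subset(0,1)\cap(a_j-1/j,\,a_j+1/j),\qquad J_j\cap(K\cup J_1\cup\cdots\cup J_{j-1})=\emptyset .$$
This is possible because $K$ is nowhere dense, and because the previous intervals miss a neighborhood of $a_j$. Every neighborhood of a point of $K$ contains infinitely many $J_j$. Every compact subset of $[0,1]\setminus K$ meets only finitely many of them.

Next we choose integers $k_j\geq1$, with $k_{j+1}>2k_j$, such that $\alpha_{k_j}$ lies in the middle third of $J_j$ and $L4^{-k_j}/c_*<|J_j|/3$. Recall that $L$ and $c_*$ do not depend on $\theta$. We set
$$\theta=\sum_{j\geq1}2^{-k_j-1}.$$
The binary expansion of $\theta$ is not eventually periodic, so $\theta$ is irrational. The marked integers are exactly the $k_j$. By Lemma~\ref{lemblock}, the block $\mathcal B(k_j,\eta_{k_j})$ is supported in a closed interval $B_j$ contained in the interior of $J_j$.

\subsubsection{The reference trajectory}

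We call \emph{block gaps} the open intervals that support the simple zigzags of these blocks. The closure of their union is $S=K\cup\bigcup_jB_j$. Let $U=(0,1)\setminus S$. We define $y^*$ as follows:
\begin{itemize}
\item on $B_j$, it is the block $\mathcal B(k_j,\eta_{k_j})$;
\item on each component of $U$, it is the idle zigzag without pause that fills this component;
\item elsewhere, it is zero.
\end{itemize}
Let $u_K=\dot y^*$. This control vanishes almost everywhere on $K$. A compact interval disjoint from $K$ meets finitely many zigzags and is covered by their closures. Every neighborhood of a point of $K$ contains a whole block. Hence $u_K$ has the three properties stated in the theorem.

Let $q^*$ be the trajectory generated by $u_K$ from $q_0=(0,\theta,0,\ldots,0)$, and let $q_1=q^*(1)$. The increment of $R$ over each block is zero, so $R=0$ outside the blocks, and $R$ follows the table of Section~\ref{secneedle} on each block. By Lemmas~\ref{lemzigzag} and~\ref{lemregister}, the trajectory $q^*$ is constrained. By Lemma~\ref{lemblock},
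$$G_1^*(1)=\sum_{j\geq1}g_{k_j}<+\infty .$$

Now let $q$ be any trajectory from $q_0$ to $q_1$. Because of the clock $x$, it is defined on $[0,1]$. It is constrained, and it satisfies $G_1(1)=G_1^*(1)$ and $G_2(1)=G_2^*(1)$. It remains to prove that $y=y^*$.

\subsubsection{The first criterion determines the active arcs}

Let $\mathcal C$ be the family of the components of $\{r>0\}$ that contain a paying arc. For $C\in\mathcal C$, let $k(C)$ and $\eta(C)$ be given by Lemma~\ref{lemrigid}. Since $\alpha_{k(C)}\in C$, the map $C\mapsto k(C)$ is injective. The unload arcs that are not paying contribute negatively to $G_1$. Therefore
\begin{align*}
G_1(1)&\leq\sum_{C\in\mathcal C}\Big(\delta_{k(C)}^2\,\eta(C)^{70}-\int_Cr^2\,dt\Big)-\int_{[0,1]\setminus\bigcup\mathcal C}r^2\,dt\\
&\leq\sum_{C\in\mathcal C}g_{k(C)}\ \leq\ \sum_{j\geq1}g_{k_j}.
\end{align*}
All these inequalities must be equalities. Since each $g_{k_j}$ is positive, every $k_j$ is of the form $k(C)$, and then $\eta(C)=\eta_{k_j}$. By Lemma~\ref{lemrigid}, the elements of $\mathcal C$ are the cores of the blocks of $q^*$, and $q$ has the same active arcs as $q^*$ in these cores. Moreover, $r=0$ outside the cores.

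There is no other active arc. Indeed, $r$ would vanish identically on it, so it would be a read arc. Its test would give $\bar s=0$ and then $v=0$, which is absurd. Hence $q$ and $q^*$ have the same active arcs, with the same modes and sizes.

\subsubsection{The second criterion determines the rest}

In a zigzag of size $h$, an active arc of mode $i$ is preceded by a time at least $(2+\rho_i)h$, and followed by a time at least $(2+\rho_i)h$. Both bounds are attained by a simple zigzag. Hence each block gap is contained in a non-idle gap of $q$. The idle gaps of $q$ are open and miss all the block gaps, so they are contained in $U$.

Over a zigzag of size $h$ with word $(i_1,\ldots,i_p)$, we have
$$\int y^2\,dt=\frac43h^3\Big(1+\sum_{l=1}^p\rho_{i_l}^3\Big).$$
For $p\geq1$, this is at most the sum of the values for the $p$ corresponding simple zigzags, with equality only if $p=1$. So the non-idle gaps of $q$ contribute to $G_2(1)$ at most as much as the blocks contribute to $G_2^*(1)$.

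An idle gap of length $\ell$ has size at most $\ell/4$. It contributes at most $\ell^3/48$, with equality only if it has no pause. So the idle gaps of $q$ inside a component $U'$ of $U$ contribute at most $|U'|^3/48$. Equality holds only if $U'$ is itself an idle gap without pause, as it is for $q^*$.

Since $G_2(1)=G_2^*(1)$, equality holds in all these estimates. Therefore $y=y^*$ on $U$, and each non-idle gap of $q$ contains exactly one block gap. Such a gap misses $U$ and the other block gaps. The union of $U$ and of the block gaps is dense in $[0,1]$, because $K$ is nowhere dense. So each non-idle gap is equal to its block gap, and its zigzag has no pause.

Thus $y=y^*$ on a dense set, and hence everywhere. It follows that $u=u_K$ almost everywhere, and that $q=q^*$. \qed

\subsection{Proof of Theorem~\ref{thmgroups}}\label{secproofgroups}

Let $f_0$ and $f_1$ be the vector fields of \eqref{eqS}. Since the system is triangular, we can assign positive integer weights to the coordinates, one after the other, so that each weight exceeds the weighted degrees of the corresponding components of $f_0$ and $f_1$. Let $N_0$ be the largest weight. Let $\mathcal V$ be the finite-dimensional space of polynomials of weighted degree at most $N_0$.

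Acting as derivations on $\mathcal V$, the fields $f_0$ and $f_1$ strictly lower the weighted degree. So any product of more than $N_0$ of them is zero. For $N\geq N_0$, there is therefore a representation $\pi$ of $\G_N$ on $\mathcal V$ whose differential sends $X_0$ to $f_0$ and $X_1$ to $f_1$.

Let $p$ and $q$ be the trajectories of \eqref{eqgroup} and \eqref{eqS} issued from $\mathbf{1}$ and $q_0$, with the same control $u$. The two linear forms $\Phi\mapsto\Phi(q(t))$ and $\Phi\mapsto(\pi(p(t))\Phi)(q_0)$ on $\mathcal V$ solve the linear equation $\dot\ell=\ell\circ(f_0+uf_1)$, with the same initial value. Hence they coincide. Since $\mathcal V$ contains the coordinate functions, $p(t)$ determines $q(t)$. A control that steers $\mathbf{1}$ to $p_K$ therefore steers $q_0$ to $q_1$, and the first item follows from Theorem~\ref{thmmain}.

The Lie algebra of $\G_N$ has a basis with rational structure constants, so $\G_N$ has a cocompact lattice by Malcev's criterion \cite[Theorem 2.12]{raghunathan}. Let $A$ be the bounded set of points reachable from $\mathbf{1}$ by \eqref{eqgroup} in time at most $1$. Applying a large dilation of $\G_N$ to this lattice, we obtain a cocompact lattice $\Lambda$ such that $\Lambda\cap AA^{-1}=\{\mathbf{1}\}$.

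A trajectory from $\Lambda$ to $\Lambda p_K$ of duration at most $1$ lifts to a trajectory from $\mathbf{1}$ to $\lambda p_K$, for some $\lambda\in\Lambda$. Then $\lambda\in AA^{-1}$, so $\lambda=\mathbf{1}$, and the control is $u_K$ by the first item.

For controllability we use the theorem of Lobry \cite{lobry}: on a compact connected manifold, a family of smooth volume-preserving vector fields that satisfies the Lie rank condition is controllable in forward time. It applies to $X_0+X_1$ and $X_0-X_1$, which generate the Lie algebra and preserve the Haar measure. This proves the second item.

Finally, projecting to the abelianization of $\G_N$ shows that any control $(u_0,u_1)$ steering $\mathbf{1}$ to $p_K$ satisfies $\int u_0\,dt=1$. So its duration is at least $1$, with equality only if $u_0=1$ almost everywhere. The third item then follows from the first. \qed

\begin{thebibliography}{99}

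\bibitem{agrachev}
A.~A. Agrachev.
Some open problems.
In \emph{Geometric Control Theory and Sub-Riemannian Geometry}, Springer INdAM Series 5, pages 1--13. Springer, 2014. arXiv:1304.2590.

\bibitem{boarotto}
F.~Boarotto and M.~Sigalotti.
Time-optimal trajectories of generic control-affine systems have at worst iterated Fuller singularities.
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 36:327--346, 2019.

\bibitem{bourdin}
L.~Bourdin and E.~Tr\'elat.
Optimal sampled-data control, and generalizations on time scales.
\emph{Math. Control Relat. Fields}, 6:53--94, 2016. arXiv:1501.07361.

\bibitem{bournez}
O.~Bournez and A.~Pouly.
A universal ordinary differential equation.
\emph{Log. Methods Comput. Sci.}, 16(1), 2020.

\bibitem{chitour}
Y.~Chitour, F.~Jean, R.~Monti, L.~Rifford, L.~Sacchelli, M.~Sigalotti and A.~Socionovo.
Not all sub-Riemannian minimizing geodesics are smooth.
Preprint, 2025.

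\bibitem{fuller}
A.~T. Fuller.
Study of an optimum non-linear control system.
\emph{J. Electronics Control}, 15:63--71, 1963.

\bibitem{kupka}
I.~Kupka.
The ubiquity of Fuller's phenomenon.
In \emph{Nonlinear Controllability and Optimal Control}, pages 313--350. Dekker, 1990.

\bibitem{lobry}
C.~Lobry.
Controllability of nonlinear systems on compact manifolds.
\emph{SIAM J. Control}, 12:1--4, 1974.

\bibitem{moore}
C.~Moore.
Unpredictability and undecidability in dynamical systems.
\emph{Phys. Rev. Lett.}, 64:2354--2357, 1990.

\bibitem{raghunathan}
M.~S. Raghunathan.
\emph{Discrete Subgroups of Lie Groups}.
Springer, 1972.

\bibitem{rossi}
T.~Rossi, A.~J.~A. Schiavoni Piazza and A.~Socionovo.
Interior singularity and branching of geodesics in real-analytic sub-Riemannian manifolds.
arXiv:2603.23068, 2026.

\bibitem{rubel}
L.~A. Rubel.
A universal differential equation.
\emph{Bull. Amer. Math. Soc. (N.S.)}, 4:345--349, 1981.

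\bibitem{sussmann86}
H.~J. Sussmann.
A weak regularity theorem for real analytic optimal control problems.
\emph{Rev. Mat. Iberoamericana}, 2:307--317, 1986.

\bibitem{sussmann87}
H.~J. Sussmann.
The structure of time-optimal trajectories for single-input systems in the plane: the general real analytic case.
\emph{SIAM J. Control Optim.}, 25:868--904, 1987.

\bibitem{zelikin}
M.~I. Zelikin and V.~F. Borisov.
\emph{Theory of Chattering Control}.
Birkh\"auser, 1994.

\end{thebibliography}

\end{document}
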